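# Quantum Boolean functions of small total influence are rotated juntas

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2008 Montanaro and Osborne conjectured quantum analogues of the Kahn–Kalai–Linial theorem and of Friedgut's junta theorem. The first was recently proved by Jiao, Lin, Luo and Zhou. We settle the second. Its direct form is false, already for total influence 2. We prove the structure theorem that replaces it: every Hermitian unitary of total influence at most $K$ is close to $e^{iA}ge^{-iA}$, where $g$ is a Boolean junta on $e^{O(K)}$ qubits and $A$ is a Hamiltonian of bounded degree and bounded normalized Hilbert–Schmidt norm. Conversely, every such operator has bounded total influence. We also show that Talagrand's influence inequality has no analogue for quantum $L^2$-influences.

## 1. Introduction

Let $\operatorname{tr}$ be the normalized trace on $M_2(\mathbb C)^{\otimes n}$. Write $\langle x,y\rangle=\operatorname{tr}(x^*y)$ and $\|x\|_p=(\operatorname{tr}|x|^p)^{1/p}$, and let $\|x\|$ be the operator norm. A *quantum Boolean function* is an operator $f$ with $f=f^*$ and $f^2=1$. It is *balanced* if $\operatorname{tr}f=0$. A *$k$-junta* is an operator that acts nontrivially on at most $k$ qubits.

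For $H\subseteq[n]$, let $E_H$ be the normalized partial trace over $H$, tensored with the identity on $H$. Put
$$\partial_jx=x-E_{\{j\}}x,\qquad \operatorname{Inf}_j(x)=\|\partial_jx\|_2^2,\qquad I(x)=\sum_j\operatorname{Inf}_j(x).$$
These are the influences of Montanaro and Osborne [13]. For diagonal operators they are the classical influences. The *degree* of an operator is the largest weight of a Pauli string in its expansion.

### 1.1. The problem and previous results

Friedgut's theorem [9] says that a classical Boolean function with $I(f)\le K$ is within squared $L^2$-distance $\varepsilon$ of an $e^{O(K/\varepsilon)}$-junta. Since a Boolean $k$-junta has total influence at most $k$, this characterizes bounded total influence up to approximation. Montanaro and Osborne [13, §11] conjectured quantum analogues of this theorem and of the KKL theorem [12]. The best results known to us are the following.

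* Rouzé, Wirth and Zhang [16] approximate a quantum Boolean function within squared distance $\varepsilon$ by a junta of size
$$2^{270\,I(f)/\varepsilon}\,I^1(f)^6/I(f)^5,\qquad\text{where } I^1(f)=\sum_j\|\partial_jf\|_1 .$$
This requires the additional parameter $I^1(f)$. They also prove a Talagrand inequality for the influences $\|\partial_jf\|_p^p$ with $1\le p<2$, with a constant of order $1/(2-p)$. Refinements and extensions appear in [3, 5, 8, 10].
* Jiao, Lin, Luo and Zhou [11] proved the quantum KKL conjecture: $\max_j\operatorname{Inf}_j(f)\ge c\,\|f-\operatorname{tr}f\|_2^2\,(\log n)/n$.

These results do not describe the quantum Boolean functions of bounded total influence.

### 1.2. New results

The direct analogue of Friedgut's theorem fails, whatever function of $K$ and $\varepsilon$ is allowed as the junta size.

**Theorem 1.** For every $\lambda>0$ and every integer $n\ge\lambda$ there is a balanced quantum Boolean function $f$ on $n+1$ qubits with $I(f)=1+\lambda$ such that
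$$\|f-g\|_2^2\ge1-e^{-\lambda/2}$$
for every operator $g$ acting on at most $n/2$ qubits. The squared Pauli coefficients of $f$ above degree $d$ sum to at most $\lambda^d/d!$.

The last assertion also rules out the verbatim analogue of Bourgain's junta theorem [4]. A quantum version of that theorem is discussed in [3, §7.2].

The example is a one-qubit observable conjugated by the evolution of a Hamiltonian of degree 2. Our main theorem says that rotations by low-degree Hamiltonians are the only obstruction.

**Theorem 2 (structure theorem).** There is an absolute constant $C$ with the following property. Let $K\ge1$ and $0<\varepsilon\le1$, and let $f$ be a quantum Boolean function with $I(f)\le K$. Then there are

* a set $H$ of at most $\exp(CK/\varepsilon^4)$ qubits,
* a quantum Boolean function $g$ acting on $H$, and
* a Hermitian $A$ with $\|A\|_2\le\pi/2$, each of whose Pauli terms acts on at most $m\le CK/\varepsilon^3$ qubits outside $H$,

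such that
$$\|f-e^{iA}ge^{-iA}\|_2^2\le\varepsilon .$$
Conversely, for any $H,g,A,m$ of this form, $e^{iA}ge^{-iA}$ is a quantum Boolean function of total influence at most $|H|+\pi^2m$.

Consequently, the following are equivalent for a family $\mathcal F$ of quantum Boolean functions on arbitrarily many qubits.

1. For every $\varepsilon>0$ there is $K$ such that each $f\in\mathcal F$ is $\varepsilon$-close in $L^2$ to a quantum Boolean function of total influence at most $K$.
2. For every $\varepsilon>0$ there is $k$ such that each $f\in\mathcal F$ is $\varepsilon$-close in $L^2$ to some $e^{iA}ge^{-iA}$, where $g$ is a Boolean $k$-junta and $A$ is Hermitian of degree at most $k$ with $\|A\|_2\le\pi/2$.

For fixed $\varepsilon$, the size $e^{O(K)}$ in Theorem 2 is the same as in Friedgut's theorem. We do not claim that the bounds in Theorem 2 are optimal. Its main ingredient is the following inequality.

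**Theorem 3 (head–tail inequality).** Let $f$ be a quantum Boolean function, $H\subseteq[n]$ and $0<\tau<1$. If $\operatorname{Inf}_j(f)\le\tau$ for all $j\notin H$, then
$$\|E_Hf-\operatorname{tr}f\|_2^2\le\frac{800}{\log(1/\tau)}\sum_{j\notin H}\operatorname{Inf}_j(f).$$

If $I(f)\le K$, take $\tau=e^{-800K/\varepsilon}$ and $H=\{j:\operatorname{Inf}_j(f)>\tau\}$. Then tracing out at most $Ke^{800K/\varepsilon}$ qubits makes $f$ constant up to squared error $\varepsilon$. The classical tribes function shows that exponential dependence on $K$ is necessary here.

For $H=\varnothing$, Theorem 3 is a dimension-free form of the quantum KKL theorem of [11], and we claim no novelty for that case. Some ingredients of Section 4 may overlap with their proof, which we do not use. What we need is the case of an arbitrary head $H$, whose qubits may have large influence.

Finally, Talagrand's classical inequality [17] strengthens KKL for Boolean functions to $\operatorname{Var}f\le C\sum_j\operatorname{Inf}_j(f)/\log(e/\operatorname{Inf}_j(f))$. No such strengthening holds in the quantum setting.

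**Theorem 4.** Let $\varphi:[0,1]\to[0,\infty)$ satisfy $\varphi(0)=0$ and $\varphi(t)/t\to0$ as $t\to0$. Then $\sum_j\varphi(\operatorname{Inf}_j(f))$ has infimum $0$ over all balanced quantum Boolean functions.

In particular, the Talagrand inequality of [16] fails at $p=2$ even for Boolean $f$.

### 1.3. The method

We adapt the strategy of Abdalla, de Dios Pont, Ramos and Taylor [1] for stable phase retrieval. They study two sums $X,Y$ of independent variables with $|X|\approx|Y|$. They split the coefficients into a bounded head and a diffuse tail, test against bounded "probes", and factor $X^2-Y^2=(X-Y)(X+Y)$. Their central point is that a diffuse tail cannot switch between the branches $X=Y$ and $X=-Y$.

Here the equation is $|f|=1$. Its branches are the connected components of the set of Hermitian unitaries on the head, and these components are labelled by the trace. A diffuse tail can move $f$ within a component, which gives Theorems 1 and 4. It cannot move $f$ between components, which is Theorem 3. For Theorem 2 we choose a random $g$ in the correct component and use the noncommutative factorization
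$$(f+g)(f-g)+(f-g)(f+g)=0$$
to rotate $g$ to $f$. No theorem of [1] is used.

## 2. Notation and standard tools

Fix a partition $[n]=H\sqcup T$ into a *head* and a *tail*, and write $E=E_H$. Call $h$ a *tail operator* if $Eh=h$.

Index the Hermitian Pauli strings $\sigma_\alpha$ by $\alpha\in(\mathbb F_2^2)^n$, so that $\sigma_\alpha\sigma_\beta$ equals $\sigma_{\alpha+\beta}$ up to a phase. They form an orthonormal basis, and we write $x=\sum_\alpha\hat x(\alpha)\sigma_\alpha$. Let
$$|\alpha|=|\operatorname{supp}\alpha\cap T|$$
be the *tail degree*. The truncations $x^{\le d}$ and $x^{>d}$ always refer to tail degree. Put
$$D(x)^2=\sum_{j\in T}\operatorname{Inf}_j(x)=\sum_\alpha|\alpha|\,|\hat x(\alpha)|^2 .$$
Then $D$ is a seminorm that vanishes on operators acting on $H$, and
$$D(Ex)\le D(x),\qquad \|x^{>d}\|_2\le D(x)/\sqrt d. \tag{2.1}$$

The map $E$ is an orthogonal projection on $L^2$ and a contraction in operator norm. Moreover,
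$$Ex=4^{-|H|}\sum_{\operatorname{supp}\alpha\subseteq H}\sigma_\alpha x\sigma_\alpha,\qquad E(gx)=E(xg)\ \text{ if $g$ acts on }H. \tag{2.2}$$

If $x,x'$ are normal and $\phi$ is $\Lambda$-Lipschitz on the union of their spectra, then for all $y$,
$$\|\phi(x)y-y\phi(x')\|_2\le\Lambda\|xy-yx'\|_2. \tag{2.3}$$
To see this, split $y$ into the mutually orthogonal blocks $PyP'$, where $P$ and $P'$ run over the eigenprojections of $x$ and $x'$.

The Pauli expansion gives $\operatorname{Inf}_j(x)=\frac18\sum_{\sigma\in\{X_j,Y_j,Z_j\}}\|[\sigma,x]\|_2^2$. Hence
$$D(xy)\le D(x)\|y\|+\|x\|D(y),\qquad D(\phi(x))\le\Lambda D(x)\ \text{ for normal }x. \tag{2.4}$$

Let $P_s$ multiply $\sigma_\alpha$ by $e^{-s|\alpha|}$. On tail operators this is the depolarizing semigroup. We use two published results.

**Hypercontractivity** [13, §8]. A Hermitian tail operator $h$ of degree at most $d$ satisfies
$$\|h\|_4\le3^{d/2}\|h\|_2. \tag{2.5}$$

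**Gradient bound** [16, Lemma 3.4]. A Hermitian tail operator $b$ with $\|b\|\le1$ satisfies, for $s>0$, the operator inequality
$$\sum_{j\in T}(\partial_jP_sb)^2\le\frac1{e^s-1}\le\frac1s. \tag{2.6}$$

## 3. A diffuse tail is almost commutative

The principle that diffuse low-degree observables behave like commuting variables is familiar from quantum central limit theorems and from the invariance principle of Qin and Yao [15]. We need the following quantitative form, which is uniform in the head.

**Lemma 5.** Let $1\le d\le L$ be integers. Suppose $x$ has tail degree at most $L$ and $\operatorname{Inf}_j(x)\le\tau$ for all $j\in T$. Then every tail operator $h$ of degree at most $d$ satisfies
$$\|[x,h]\|_2\le(20L/d)^d\sqrt\tau\,\|h\|_2 .$$

*Proof.* Call a label *short* if it is supported on at most $d$ qubits, all in $T$. Take $\alpha,\beta$ with $\hat x(\alpha)\hat h(\beta)\ne0$. Let $\gamma$ be the restriction of $\beta$ to $\{j:\alpha_j=\beta_j\neq0\}$, and write $\alpha=\alpha'+\gamma$ and $\beta=\beta'+\gamma$. Then:

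* $\gamma$ is short, and its support is disjoint from those of $\alpha'$ and $\beta'$;
* $\rho:=\alpha+\beta=\alpha'+\beta'$ satisfies $|\rho|\le2L$;
* $\beta'$ is short and $\operatorname{supp}\beta'\subseteq\operatorname{supp}\rho$;
* $\sigma_\alpha$ and $\sigma_\beta$ commute unless the supports of $\alpha'$ and $\beta'$ meet.

Write $\alpha'\sim\beta'$ when these supports meet. Define
$$G(\alpha')=\sum_\gamma|\hat x(\alpha'+\gamma)|^2,\qquad B(\beta')=\sum_\gamma|\hat h(\beta'+\gamma)|^2,$$
where $\gamma$ runs over short labels with support disjoint from that of $\alpha'$, respectively $\beta'$.

By Cauchy–Schwarz in $\gamma$, the coefficient of $\sigma_\rho$ in $[x,h]$ has modulus at most $2\sum\sqrt{G(\alpha')B(\beta')}$. This sum is over pairs $\alpha'\sim\beta'$ with $\alpha'+\beta'=\rho$, with $\beta'$ short and $\operatorname{supp}\beta'\subseteq\operatorname{supp}\rho$. For $|\rho|\le2L$ it has at most
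$$3^d\sum_{l\le d}\binom{2L}l\le(6eL/d)^d$$
terms. Apply Cauchy–Schwarz again and sum over $\rho$:
$$\|[x,h]\|_2^2\le4(6eL/d)^d\sum_{\beta'\text{ short}}B(\beta')\sum_{\alpha'\sim\beta'}G(\alpha').$$

A label $\alpha$ with $|\alpha|\le L$ has at most $(eL/d)^d$ decompositions $\alpha'+\gamma$ with disjoint supports and $\gamma$ short. The inner sum is therefore at most
$$(eL/d)^d\sum_{j\in\operatorname{supp}\beta'}\operatorname{Inf}_j(x)\le(eL/d)^d\,d\tau .$$
Likewise $\sum_{\beta'}B(\beta')\le2^d\|h\|_2^2$. Since $4d\le4^d$, we obtain
$$\|[x,h]\|_2^2\le(48e^2L^2/d^2)^d\,\tau\|h\|_2^2 .$$
Finally, $48e^2<400$. ∎

## 4. Proof of Theorem 3

Put $b=Ef$, $V=\|b-\operatorname{tr}f\|_2^2$ and $J=D(f)^2$. We may assume $V>0$, and then $J\ge V>0$. All sums over $j$ in this section run over $T$.

We use semigroup interpolation, as in [6, 16]. For $s>0$ our probes are the Hermitian tail operators $h_j=\partial_jP_sb$. By (2.6) and the Pauli expansion,
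$$\sum_jh_j^2\le\frac1s,\qquad\sum_j\|h_j\|_2^2\le J,\qquad\sum_j\|h_j^{>d}\|_2^2\le Je^{-2sd}. \tag{4.1}$$
Define
$$\Phi(s)=\sum_j\langle\partial_jf,h_j\rangle=\sum_\alpha|\alpha|e^{-s|\alpha|}\,|\hat b(\alpha)|^2 .$$
Then
$$\int_0^\infty\Phi(s)\,ds=V,\qquad0\le\Phi(s)\le Je^{-s}. \tag{4.2}$$

**Lemma 6.** For all $s>0$ and all integers $1\le d\le L$,
$$\frac{\Phi(s)}J\le2e^{-sd}+\frac1{\sqrt{Ls}}+2(20L/d)^d\,\tau^{1/4}.$$

*Proof.* The map $\Pi x=\frac12(x+fxf)$ is the orthogonal projection onto the operators commuting with $f$. Write $\partial_jf=u_j+v_j$ with $u_j=\Pi\partial_jf$. Then $\|u_j\|_2^2+\|v_j\|_2^2=\operatorname{Inf}_j(f)$.

*The commuting part.* We have $u_j=f-\Pi E_{\{j\}}f$, and $\Pi E_{\{j\}}f$ is a Hermitian contraction commuting with $f$. Hence $fu_j\ge0$, and
$$\|u_j\|_1=\operatorname{tr}(fu_j)=\langle f,\partial_jf\rangle=\operatorname{Inf}_j(f).$$
It follows that
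$$\|u_j\|_{4/3}\le\|u_j\|_1^{1/2}\|u_j\|_2^{1/2}\le\tau^{1/4}\operatorname{Inf}_j(f)^{1/2}.$$
Use Hölder's inequality and (2.5) on $h_j^{\le d}$, and Cauchy–Schwarz on $h_j^{>d}$. With (4.1) this gives
$$\sum_j|\langle u_j,h_j\rangle|\le J\big(3^{d/2}\tau^{1/4}+e^{-sd}\big). \tag{4.3}$$

*The anticommuting part.* Since $h-\Pi h=\frac12f[f,h]$,
$$\sum_j|\langle v_j,h_j\rangle|\le\frac{\sqrt J}2\Big(\sum_j\|[f,h_j]\|_2^2\Big)^{1/2}. \tag{4.4}$$
Let $\chi(t)=\max(-1,\min(t,1))$ and $\tilde f=\chi(f^{\le L})$. Then $\|\tilde f\|\le1$. Since $\chi(f)=f$, (2.3) and (2.1) give
$$\|f-\tilde f\|_2\le\sqrt{J/L},\qquad\|[\tilde f,h]\|_2\le\|[f^{\le L},h]\|_2\quad\text{for every }h.$$
Decompose
$$[f,h_j]=[f-\tilde f,h_j]+[\tilde f,h_j^{>d}]+[\tilde f,h_j^{\le d}].$$
By (4.1), and by Lemma 5 applied to $x=f^{\le L}$,
$$\begin{aligned}
\sum_j\|[f-\tilde f,h_j]\|_2^2&\le4\operatorname{tr}\Big((f-\tilde f)^2\sum_jh_j^2\Big)\le\frac{4J}{Ls},\\
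\sum_j\|[\tilde f,h_j^{>d}]\|_2^2&\le4Je^{-2sd},\\
\sum_j\|[\tilde f,h_j^{\le d}]\|_2^2&\le(20L/d)^{2d}\,\tau J .
\end{aligned}$$
So the right side of (4.4) is at most $J\big((Ls)^{-1/2}+e^{-sd}+\frac12(20L/d)^d\sqrt\tau\big)$. Adding (4.3) proves the lemma. ∎

It remains to choose the scale. Let $M=J/V$. There is $s$ such that
$$r:=4Ms\ge1\qquad\text{and}\qquad\Phi(s)\ge J/r^2 .$$
Indeed, otherwise (4.2) would give
$$V\le\frac J{4M}+\int_{1/(4M)}^\infty\frac{J\,ds}{(4Ms)^2}=\frac V2 .$$

Fix such an $s$ and put $\ell=\log(8r^2)>2$. By (4.2), $s\le2\log r\le\ell$. Choose
$$d=\lceil\ell/s\rceil\le 2\ell/s=8M\ell/r,\qquad L=d\lceil8r^4\rceil\le9r^4d .$$
Then $2e^{-sd}\le1/(4r^2)$ and $Ls\ge16r^4$. Lemma 6 therefore gives $1/(2r^2)\le2(180r^4)^d\tau^{1/4}$. Hence
$$\tau^{-1/4}\le(720r^6)^d\le e^{4\ell d}.$$
Since $\ell^2/r=\sqrt8\,\ell^2e^{-\ell/2}\le16\sqrt8\,e^{-2}<6.2$, we conclude that
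$$\log(1/\tau)\le16\ell d\le128M\ell^2/r\le800\,J/V .$$
This is Theorem 3. ∎

## 5. Proof of Theorem 2

We first prove the converse. By (2.4),
$$D(e^{iA}ge^{-iA})\le2D(A)\le2\sqrt m\,\|A\|_2\le\pi\sqrt m .$$
Each qubit of $H$ has influence at most 1, so the total influence is at most $|H|+\pi^2m$.

For the direct statement, Steps 1–4 find a Boolean junta $g$ for which $f+g$ has few eigenvalues near zero. Step 5 turns this into a rotation.

### Step 1. The head

Set
$$\eta=\varepsilon/121,\qquad d=\lceil K/\eta^4\rceil,\qquad\tau=e^{-800d},\qquad k=\lceil K/\tau\rceil .$$
Then $k\le\exp(CK/\varepsilon^4)$. If $n\le k$, take $H=[n]$, $g=f$ and $A=0$.

Otherwise let $H$ consist of the $k$ most influential qubits. Every tail qubit has influence at most $K/k\le\tau$. Theorem 3 gives $\|Ef-\operatorname{tr}f\|_2\le\sqrt{K/d}\le\eta^2$.

Choose a quantum Boolean function $g_0$ on $H$ whose trace $\mu$ satisfies $|\mu-\operatorname{tr}f|\le2^{-k}\le\eta^4$. We then have
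$$\|Ef-\mu\|_2\le\eta,\qquad\|f^{>d}\|_2\le\eta^2,\qquad20^d\sqrt\tau\le e^{-d}\le\eta^2. \tag{5.1}$$

Let $g=Ug_0U^*$, where $U$ is a Haar-distributed unitary on $H$. Write $\mathbb E$ for expectation over $U$. Put
$$y=f+g,\qquad z=f-g,\qquad S=(y^2+\eta^2)^{-1}.$$
From $f^2=g^2=1$ we get the standard relations for a pair of projections (compare [2]):
$$yz=-zy,\qquad y^2+z^2=4,\qquad gy+yg=y^2 .$$
Also $y^2=2+fg+gf$ commutes with $f$ and $g$, and hence so does $S$.

### Step 2. An identity from Haar invariance

We use a Schwinger–Dyson identity, of the kind used for sums of random matrices in [14]. Let
$$R=(y-i\eta)^{-1}=yS+i\eta S .$$
Fix a Pauli string $\sigma$ on $H$. The law of $g$ is invariant under $g\mapsto e^{it\sigma}ge^{-it\sigma}$. At $t=0$ this flow has $\dot g=i[\sigma,g]$ and $\dot R=-R\dot gR$. Differentiating the constant quantity $\mathbb E\operatorname{tr}(\sigma gR)$ gives
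$$\mathbb E\operatorname{tr}\big(gR-(\sigma g\sigma)R-(\sigma gR\sigma)gR+(\sigma gRg\sigma)R\big)=0 .$$
Average over $\sigma$ using (2.2). Since $Eg=\mu$ and $E(gRg)=ER$,
$$\mathbb E\operatorname{tr}\big(gR-\mu R-(E(gR))^2+(ER)^2\big)=0. \tag{5.2}$$

Write $ER=p_1+ip_2$ and $E(gR)=\frac12E(gR+Rg)=q_1+iq_2$, where
$$p_1=E(yS),\qquad p_2=\eta ES,\qquad q_1=\tfrac12E(y^2S),\qquad q_2=\eta E(gS).$$
All four operators are Hermitian. The real part of (5.2) reads
$$\mathbb E\|p_2\|_2^2=\mathbb E\Big[\|p_1\|_2^2+\|q_2\|_2^2+\operatorname{tr}(q_1-q_1^2)-\mu\operatorname{tr}p_1\Big]. \tag{5.3}$$
We will bound the expression in brackets for every $U$.

### Step 3. A commutator with small partial trace

Let $w=yzS$ and $c=E[f,w]$. Since $\|yS\|\le1/(2\eta)$ and $\|z\|\le2$, we have $\|w\|\le1/\eta$.

By (2.2), $E[g,w]=0$. Thus $c=E[y,w]=E[z,w]$. Since $y$ and $z$ anticommute, this says
$$c=2E(zy^2S)=-2E(yz^2S). \tag{5.4}$$
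The first formula shows that $c$ is a Hermitian tail operator with $\|c\|\le4$. We claim that
$$\|c\|_2\le7\eta. \tag{5.5}$$

The function $t\mapsto t^2/(t^2+\eta^2)$ is bounded by 1 and is $\eta^{-1}$-Lipschitz. Also $D(y)=D(z)=D(f)\le\sqrt K$. So (5.4), (2.1) and (2.4) give
$$D(c)\le2\sqrt K\,(1+2/\eta)\le6\sqrt K/\eta,\qquad\text{and hence}\qquad\|c^{>d}\|_2\le6\eta .$$

Now let $h=c^{\le d}$. It is a Hermitian tail operator, so
$$\|h\|_2^2=\operatorname{tr}(hc)=\operatorname{tr}(h[f,w])=\operatorname{tr}([h,f]w)\le\eta^{-1}\|[f,h]\|_1 .$$
By Hölder's inequality, Lemma 5 with $L=d$, and (5.1),
$$\|[f,h]\|_1\le2\|f^{>d}\|_2\|h\|_2+\|[f^{\le d},h]\|_2\le3\eta^2\|h\|_2 .$$
Therefore $\|h\|_2\le3\eta$. It follows that $\|c\|_2^2\le45\eta^2$, which proves (5.5).

### Step 4. Few small eigenvalues

We have $4yS=y^3S+yz^2S$, so (5.4) gives
$$p_1=\tfrac14E(y^3S)-\tfrac18c .$$
Since $\|y^3S\|\le2$ and $\|c\|\le4$, we get $\|p_1\|\le1$.

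Next, $g=(y-z)/2$ and $\eta^2zS=z-zy^2S$. Using (5.4) and $Ez=Ef-\mu$, we obtain
$$q_2=\frac\eta2p_1-\frac{Ef-\mu}{2\eta}+\frac c{4\eta}.$$
By (5.1) and (5.5), $\|q_2\|_2\le\frac\eta2+\frac12+\frac74\le\frac52$.

Finally, $q_1-q_1^2\le\frac14$ and $|\mu|\le1$. Substituting these bounds in (5.3) gives
$$\mathbb E\|p_2\|_2^2\le1+\tfrac{25}4+\tfrac14+1<9 .$$
Fix $U$ with $\|p_2\|_2\le3$. Then $\eta\operatorname{tr}S=\operatorname{tr}p_2\le3$. Since $\mathbf 1_{[-\eta,\eta]}(y)\le2\eta^2S$,
$$\operatorname{tr}\mathbf 1_{[-\eta,\eta]}(f+g)\le6\eta. \tag{5.6}$$

### Step 5. The rotation

We use a Lipschitz version of the direct rotation between two subspaces [7]. The unitary $W=fg$ satisfies
$$f=Wg,\qquad gWg=W^*,\qquad y^2=2+W+W^* .$$

Define a continuous real function $\psi$ on the unit circle as follows. For $|\theta|\le\pi-\eta$ put $\psi(e^{i\theta})=\theta/2$. On the two remaining arcs let $\psi$ be affine in $\theta$, with $\psi(-1)=0$. Then $|\psi|\le\pi/2$ and $\psi(\bar\zeta)=-\psi(\zeta)$. The Lipschitz constant of $\psi$ is at most $\pi/(2\eta)$ for arc length, and so at most $3/\eta$ for Euclidean distance.

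Let $A_0=\psi(W)$. Then $gA_0g=\psi(W^*)=-A_0$, so $e^{iA_0}ge^{-iA_0}=e^{2iA_0}g$. The unitaries $e^{2iA_0}$ and $W$ agree except on the eigenspaces of $W$ with $\pi-\eta<|\theta|\le\pi$. On those eigenspaces $y^2=4\cos^2(\theta/2)\le\eta^2$. By (5.6),
$$\|f-e^{iA_0}ge^{-iA_0}\|_2^2=\|W-e^{2iA_0}\|_2^2\le24\eta .$$

By (2.4), $D(A_0)\le3D(W)/\eta\le3\sqrt K/\eta$. Put $m=\lceil K/\eta^3\rceil$ and $A=A_0^{\le m}$. Then $A$ is Hermitian, $\|A\|_2\le\pi/2$, and $\|A-A_0\|_2\le3\sqrt\eta$ by (2.1). By (2.3), $\|e^{iA}-e^{iA_0}\|_2\le3\sqrt\eta$. Hence
$$\|f-e^{iA}ge^{-iA}\|_2\le(\sqrt{24}+6)\sqrt\eta\le11\sqrt\eta=\sqrt\varepsilon .$$
This proves Theorem 2. ∎

## 6. The counterexamples

**Proof of Theorem 1.** Label the qubits $0,1,\dots,n$. Choose $a$ with $\sin^2a=\lambda/n$, and put
$$\Theta=a\sum_{j=1}^nZ_j,\qquad f=Z_0\cos\Theta+X_0\sin\Theta=e^{-iY_0\Theta/2}Z_0\,e^{iY_0\Theta/2}.$$
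This is a balanced quantum Boolean function. We have
$$e^{i\Theta}=\sum_{Q\subseteq[n]}i^{|Q|}(\sin a)^{|Q|}(\cos a)^{n-|Q|}\prod_{j\in Q}Z_j .$$
Sets of even size contribute to $\cos\Theta$, and sets of odd size to $\sin\Theta$. So the Pauli expansion of $f$ has one term for each $Q$. That term has support $\{0\}\cup Q$ and squared coefficient
$$(\lambda/n)^{|Q|}(1-\lambda/n)^{n-|Q|}.$$

These weights form the law of a random set $Q$ containing each element of $[n]$ independently with probability $\lambda/n$. Therefore $I(f)=1+\mathbb E|Q|=1+\lambda$. The weight above degree $d$ is
$$\mathbb P(|Q|\ge d)\le\binom nd(\lambda/n)^d\le\lambda^d/d! .$$
If $g$ acts on a set $B$ of at most $n/2$ qubits, Parseval's identity gives
$$\|f-g\|_2^2\ge\mathbb P(Q\not\subseteq B)\ge1-(1-\lambda/n)^{n/2}\ge1-e^{-\lambda/2}.\qquad∎$$

**Proof of Theorem 4.** Take $m\ge3$ head qubits indexed by $\mathbb Z/m\mathbb Z$. Let $\Sigma_j$ swap qubits $j$ and $j+1$. For $j\in\mathbb Z$ and $0\le u\le1$, put
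$$F(j+u)=e^{i\pi u\Sigma_j/2}\,Z_j\,e^{-i\pi u\Sigma_j/2}.$$
At $u=1$ this equals $Z_{j+1}$. Thus $F$ is a well-defined $m$-periodic path of balanced quantum Boolean functions. It is $\pi$-Lipschitz in operator norm. On $[j,j+1]$ it acts only on qubits $j$ and $j+1$.

Add $N$ tail qubits, with computational basis indexed by $x\in\{\pm1\}^N$. Let $G(x)=N^{-1/2}\sum_lx_l$ and
$$f=\sum_xF(mG(x))\otimes|x\rangle\langle x| .$$
This is a balanced quantum Boolean function. Flipping one bit changes $G$ by $2/\sqrt N$. So each tail qubit has influence at most $\frac14(2\pi m/\sqrt N)^2=\pi^2m^2/N$.

For a head qubit $j$ and uniformly random $x$,
$$\operatorname{Inf}_j(f)\le\mathbb P\Big(G(x)\in\Big[\frac{j-1}m,\frac{j+1}m\Big]+\mathbb Z\Big).$$
By unimodality, a standard Gaussian reduced modulo 1 has density at most $1+(2\pi)^{-1/2}<3/2$. By the central limit theorem, all head influences are therefore at most $3/m$ once $N$ is large.

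Let $\omega(t)=\sup_{0<u\le t}\varphi(u)/u$. For large $m$, and $N$ large in terms of $m$, we obtain
$$\sum_j\varphi(\operatorname{Inf}_j(f))\le3\,\omega(3/m)+\pi^2m^2\,\omega(\pi^2m^2/N).$$
Let $N\to\infty$ and then $m\to\infty$. ∎

## References

1. P. Abdalla, J. de Dios Pont, J. P. G. Ramos, M. A. Taylor, *Stable phase retrieval for spans of independent random variables*, arXiv:2607.06693.
2. J. Avron, R. Seiler, B. Simon, *The index of a pair of projections*, J. Funct. Anal. 120 (1994).
3. D. P. Blecher, L. Gao, B. Xu, *Geometric influences on quantum Boolean cubes*, arXiv:2409.00224.
4. J. Bourgain, *On the distribution of the Fourier spectrum of Boolean functions*, Israel J. Math. 131 (2002).
5. F. Chang, P. Li, *Quantum Talagrand-type inequalities via variance decay*, arXiv:2601.01900.
6. D. Cordero-Erausquin, M. Ledoux, *Hypercontractive measures, Talagrand's inequality, and influences*, Lecture Notes in Math. 2050 (2012).
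7. C. Davis, W. M. Kahan, *The rotation of eigenvectors by a perturbation. III*, SIAM J. Numer. Anal. 7 (1970).
8. Y. Dong, L. Gao, F. Ou, P. Yao, H. Zhou, *Dimension-free approximate tensorization of quantum hypercontractivity for qudit depolarizing semigroups*, arXiv:2606.17729.
9. E. Friedgut, *Boolean functions with low average sensitivity depend on few coordinates*, Combinatorica 18 (1998).
10. Y. Jiao, W. Lin, S. Luo, D. Zhou, *Quantum KKL-type inequalities revisited*, arXiv:2411.12399.
11. Y. Jiao, W. Lin, S. Luo, D. Zhou, *The quantum KKL conjecture*, arXiv:2609.21900.
12. J. Kahn, G. Kalai, N. Linial, *The influence of variables on Boolean functions*, FOCS 1988.
13. A. Montanaro, T. J. Osborne, *Quantum boolean functions*, Chicago J. Theoret. Comput. Sci. (2010); arXiv:0810.2435.
14. L. Pastur, V. Vasilchuk, *On the law of addition of random matrices*, Comm. Math. Phys. 214 (2000).
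15. M. Qin, P. Yao, *Nonlocal games with noisy maximally entangled states are decidable*, SIAM J. Comput. 50 (2021).
16. C. Rouzé, M. Wirth, H. Zhang, *Quantum Talagrand, KKL and Friedgut's theorems and the learnability of quantum Boolean functions*, Comm. Math. Phys. 405 (2024), 95; arXiv:2209.07279.
17. M. Talagrand, *On Russo's approximate zero-one law*, Ann. Probab. 22 (1994).
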